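\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\C}{{\bf C}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem A}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Iwasawa $\mu$-Invariants and Coefficient Fields of Newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the cyclotomic $\mu$-invariants of a weight two newform with an
arbitrary coefficient field $K$ at the ordinary primes above a large prime
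$p$.  We prove that their sum, weighted by local degrees, is at most
$\frac{9}{10}[K:\Q]$, and that they all vanish if $p$ is inert in the
maximal real subfield of $K$.  It follows that the dual Selmer group of a
non-CM elliptic curve over $\Q$ is finitely generated over $\zp$ in the
cyclotomic $\zp$-extension of an abelian field of exponent $m$, for all
large ordinary $p$ such that $p$ and $-1$ generate $(\Z/m\Z)^{\times}$.
The proof compares two archimedean norms of a sum of modular symbols over
Teichm\"uller representatives.
\end{abstract}

\section{Introduction} \label{intro}

\subsection{$\mu$-invariants of modular forms}

Ferrero and Washington \cite{fw} proved that the $p$-adic $L$-function of a
Dirichlet character has trivial $\mu$-invariant.  The same is expected of a
$p$-ordinary cusp form with irreducible residual representation.  This was
conjectured for elliptic curves by Greenberg
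\cite[Conjecture 1.11]{greenberg}, and the general case is discussed in
\cite{epw}.  The vanishing is known for certain reducible representations
\cite{gv}, and it passes from a form to those congruent to it
\cite{gv,epw}.  For an elliptic curve over $\Q$, Chakravarthy \cite{chak}
showed that $\mu \le 1$ at all but finitely many ordinary primes.

Let $f$ be a newform of weight two, level $N$, and any character.  Let $K$
be its coefficient field and $K^+$ the maximal real subfield of $K$.  To
each prime $\mf{p}$ of $K$ above $p \nmid N$ at which $f$ is ordinary, there
is attached a $p$-adic $L$-function over the cyclotomic $\zp$-extension of
$\Q$, and we denote its $\mu$-invariant by $\mu_{\mf{p}}(f)$.  We fix $f$
and let $p$ vary.  The expectation is then that $\mu_{\mf{p}}(f) = 0$ for
almost all $\mf{p}$.  When $L(f,1) = 0$, the constant term of the $p$-adic
$L$-function gives no information on this for any $\mf{p}$.  Our main
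result is the following.

\begin{thm}
  The following hold for all sufficiently large primes $p$.
  \begin{enumerate}
    \item[a.] Summing over the ordinary primes $\mf{p}$ above $p$, we have
    $$
      \sum_{\mf{p}} [K_{\mf{p}}:\Q_p]\, \mu_{\mf{p}}(f) \le \frac{9}{10}[K:\Q].
    $$
    In particular, if all primes above $p$ are ordinary, then
    $\mu_{\mf{p}}(f) = 0$ for at least one of them.
    \item[b.] If $p$ is inert in $K^+$, then $\mu_{\mf{p}}(f) = 0$ for every
    ordinary $\mf{p}$ above $p$.
  \end{enumerate}
\end{thm}

Part b settles the question for almost all primes when $K$ is $\Q$ or
imaginary quadratic.  It therefore covers elliptic curves over $\Q$ and
their twists by characters of order $2$, $3$, $4$, and $6$.  The
consequences for Selmer groups over abelian fields are given in Corollary
\ref{selmer}.  For general $K$, the theorem falls short of the conjecture:
when there are several primes above $p$ in $K^+$, we do not prove that each
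$\mu_{\mf{p}}(f)$ vanishes.  Nor do we prove anything for small $p$.

\subsection{Sums of modular symbols}

Let $H$ be the group of $(p-1)$st roots of unity in $\zp$.  Let $[r]$ denote
the plus modular symbol of $f$ at $r \in \Q/\Z$, scaled to lie in the ring of
integers $\mc{O}$ of $K$.  The $p$-adic $L$-functions in question are
all assembled from the sums
\begin{equation} \label{theta}
  \theta_n(a) = \sum_{\eta \in H} [\eta a/p^n].
\end{equation}
Let $\mf{c}_n$ be the ideal of $\mc{O}$ generated by the differences
$\theta_n(a)-\theta_n(a')$ with $a$ and $a'$ prime to $p$.  It is divisible
by $\mf{p}^{\mu_{\mf{p}}(f)}$ for every $n$.  We prove that $\mf{c}_n$ is
nonzero and has norm at most $p^{9[K:\Q]/10}$ when $n \log p$ is about
$p^{7/9}$ (Theorem \ref{ideal}).

The reason is archimedean.  If $\mf{c}_n$ had larger norm, then the values of
$\theta_n$ would lie in a translate of a lattice whose spacing exceeds the
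root mean square of $\theta_n$.  Up to a constant, $\theta_n$ would then be
supported on a sparse set, and its $L^{4/3}$-norm would be much smaller than
its $L^2$-norm.  We rule this out by bounding the latter from above and the
former from below.

\subsection{The two estimates}

The upper bound (Section \ref{upper}) comes down to sums of products of two
Fourier coefficients of $f$ over a lattice of index $p^n$.  We estimate them
in absolute value by a sieve, as Holowinsky \cite{holowinsky} and Blomer and
Michel \cite{bm} do in problems of equidistribution.  This saves only a
power of $\log p^n$.  With our choice of $n$, however, that is a power of
$p$.

For the lower bound (Section \ref{lower}), we pair $\theta_n$ with a
truncation of its Fourier series.  The pairing is a first moment of the kind
computed by Rohrlich \cite{rohrlich} and Chinta \cite{chinta}.  The main work
is to bound the $L^4$-norm of the truncation, which depends on linear
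relations among elements of $H$ modulo $p^n$.  Such relations cannot be
excluded at our precision, and Section \ref{teich} supplies what is needed to
live with them.  The arithmetic conclusions are drawn in Section
\ref{iwasawa}.

\section{Eichler integrals} \label{eichler}

Implied constants may depend on $f$, on an arbitrarily small $\ep > 0$, and
on any parameter described as fixed.  The letter $\ell$ denotes a prime,
$\tau$ is the divisor function, and $e(z) = e^{2\pi i z}$.

Write $f = \sum a_m e(mz)$, and let $\psi$ be its character.  Set
$b_m = a_m/m$ and $g(m) = |a_m|/\sqrt{m}$.  We use the standard facts
\begin{equation} \label{standard}
  g(m) \le \tau(m), \qquad \sum_{m \le Y} |a_m|^2 \sim c_f Y^2, \qquad
  |f(x+iy)| \ll y^{-1},
\end{equation}
where $c_f > 0$.  We also have
\begin{equation} \label{satotate}
  \sum_{\ell \le Y} \frac{g(\ell)}{\ell} \le
  \Bigl(\frac{8}{3\pi}+o(1)\Bigr) \log\log Y.
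\end{equation}
Indeed, the mean of $g(\ell)$ is $8/(3\pi)$ for $f$ without complex
multiplication by the Sato--Tate theorem \cite[Theorem B]{blght}, and it is
$2/\pi$ otherwise by Hecke's equidistribution theorem.

For $z$ in the upper half-plane, let
$$
  F(z) = 2\pi i \int_{i\infty}^z f(t)\,dt = \sum_{m \ge 1} b_m e(mz).
$$
The integral also defines $F$ on $\Q/\Z$.  The image $f^*$ of $f$ under the
Fricke operator is $w\bar{f}$, where $|w| = 1$ and $\bar{f}$ is the newform
with conjugate coefficients.  Let $F^*$ be the corresponding integral of
$f^*$.

\begin{lemma} \label{functional}
  Let $c \ge 1$ be prime to $Na$, and let $Naa^* \equiv -1 \bmod c$.  For
  $y > 0$, we have
  $$
    F\Bigl(\frac{a}{c}\Bigr) = F\Bigl(\frac{a}{c}+iy\Bigr)
    - \psi(c)F^*\Bigl(\frac{a^*}{c}+\frac{i}{Nc^2y}\Bigr).
  $$
  In particular, $F(a/c) = -\psi(c)F^*(a^*/c)$.
\end{lemma}

\begin{proof}
  Write $-Naa^*-bc = 1$.  The matrix
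  $$
    \begin{pmatrix} Na & b \\ Nc & -Na^* \end{pmatrix} =
    \begin{pmatrix} -b & a \\ Na^* & c \end{pmatrix}
    \begin{pmatrix} 0 & -1 \\ N & 0 \end{pmatrix}
  $$
  pulls $f(z)dz$ back to $\psi(c)f^*(z)dz$.  It takes $i\infty$ to $a/c$
  and $a^*/c+i/(Nc^2y)$ to $a/c+iy$.  This gives the first formula, and
  the second follows on letting $y$ tend to infinity.
\end{proof}

The next lemma is a case of Makarov's inequality for Bloch functions
\cite{makarov}.

\begin{lemma} \label{bloch}
  For $0 < y \le 1/2$, we have
  $\int_0^1 |F(x+iy)|^4\,dx \ll (\log y)^2$.
\end{lemma}

\begin{proof}
  Write $F^2 = \sum c_m e(mz)$.  As $(F^2)' = 4\pi i Ff$, Parseval's identity
  and \eqref{standard} give
  $\sum m^2|c_m|^2 e^{-4\pi my} \ll y^{-2}|\log y|$.  Hence
  $\sum_{Y \le m < 2Y} |c_m|^2 \ll \log 2Y$, and we sum over dyadic $Y$.
\end{proof}

From now on, $p$ is a sufficiently large prime, and $q = p^n$ is such that
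$L = \log q$ satisfies
\begin{equation} \label{level}
  p^{7/9} \le L \le 2p^{7/9}.
\end{equation}
We set $R = Lp^{-1/100}$ and $M = e^R$, so that $M = q^{o(1)}$.  Norms and
inner products of functions on $\Z/q\Z$ are taken with respect to the uniform
probability measure.  The function to be studied is
$$
  \Theta(a) = \sum_{\eta \in H} F(\eta a/q).
$$
For $\xi \in \Z/q\Z$, let $\{\xi\}$ denote its least positive representative.

\begin{lemma} \label{fourier}
  If $\gcd(\xi,q) \le M$, then
  $$
    \frac{1}{q} \sum_{a \bmod q} F(a/q)e(-\xi a/q) = b_{\{\xi\}} + O(q^{-1/5}).
  $$
\end{lemma}

\begin{proof}
  Reduce each $a/q$ to lowest terms and apply Lemma \ref{functional} with
  $y = q^{-3/2}$.  The first term contributes
  $$
    \sum_{m \equiv \xi \bmod q} b_m e^{-2\pi my} = b_{\{\xi\}} + O(q^{-1/4+\ep}).
  $$
  The contribution of the second is at most
  $$
    \frac{1}{q} \sum_{c \mid q} \sum_{m \ge 1} |b_m| e^{-2\pi m/(Nc^2y)}
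    |S(\xi,mN^{-1};c)|.
  $$
  Weil's bound \cite[Corollary 11.12]{ik} shows that the Kloosterman sum is at
  most $\tau(q)(Mq)^{1/2}$ in absolute value.  As $c^2y \le q^{1/2}$, the
  total is $O(q^{-1/4+\ep})$.
\end{proof}

\section{Teichm\"uller representatives} \label{teich}

In this section, we show that few elements of $H$ are close to algebraic
numbers of small height.  Similar transfers of congruences to number fields
are made in \cite{bgks}.  Let $h$ be the absolute logarithmic Weil height.
If $x \in \overline{\Q}_p$ is nonzero and has degree at most $k$ over $\Q$,
then
\begin{equation} \label{liouville}
  |x|_p \ge e^{-kh(x)}.
\end{equation}
We call $\alpha \in \overline{\Q}_p$ {\em $\delta$-close} if
$|\alpha-\eta|_p \le q^{-\delta}$ for some $\eta \in H$, which is then unique.

\begin{lemma} \label{dependent}
  Fix $k$, $r$, $C$, and $\delta > 0$.  Let $D \subset \overline{\Q}_p$ be a
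  number field of degree at most $k$.
  \begin{enumerate}
    \item[a.] Any $r$ elements of $D$ that are $\delta$-close and have height
    $o(Lp^{-1/r})$ are multiplicatively dependent.
    \item[b.] There are $O(\log p)$ elements of $D$ that are $\delta$-close and
    have height at most $C\log p$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $\alpha_i$ be close to $\eta_i$ for $1 \le i \le r$.  By the pigeonhole
  principle, $\prod \eta_i^{e_i} = 1$ for some integers $e_i$, not all zero,
  with $|e_i| \le p^{1/r}$.  Then $x = \prod \alpha_i^{e_i} - 1$ has height
  $o(L)$ and $|x|_p \le e^{-\delta L}$, so $x = 0$ by \eqref{liouville}.

  For part b, we apply part a with $r = 2$.  The elements in question generate
  a group of rank at most one.  By Northcott's theorem, this group is finitely
  generated, its torsion has bounded order, and the heights of its other
  elements are bounded away from zero in terms of $k$.  The count follows.
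\end{proof}

We say that $\eta \in H$ has {\em size at most $Z$} if
$|\eta-u/v|_p \le q^{-1/2}$ for some nonzero integers $u$ and $v$ with
$|u|,|v| \le Z$.  We call $\eta$ {\em small} if it has size at most
$p^{200}$.  By Lemma \ref{dependent}b, there are $O(\log p)$ small elements.

\begin{lemma} \label{linear}
  Let $x \in H$.  There are $O(p^{\ep})$ elements $y \in H$ for which
  $|y-l_y(x)|_p \le q^{-1/2}$ for some polynomial $l_y = (m_1+m_2X)/m_3$ with
  integers $|m_i| \le p^{200}$.
\end{lemma}

\begin{proof}
  Choose $l_y$, necessarily nonzero, for each such $y$, and sort the $y$ into
  classes according to $l_y$ modulo scalars.  Within a class, the ratios
  $l_y/l_{y'}$ are rational numbers of height $O(\log p)$ that are close to
  $y/y'$.  Each class therefore has $O(\log p)$ elements.

  Fix $k > 1/\ep$.  We may assume that there are more than $kp^{1/k}$ classes,
  and we pick a representative of each.  Two distinct sets of $k$
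  representatives then have the same product in $H$.  The two corresponding
  products of the $l_y$ are distinct by unique factorization.  Their
  difference, cleared of denominators, is a nonzero $Q \in \Z[X]$ of degree at
  most $k$, with coefficients bounded by $p^{O(1)}$, such that
  $|Q(x)|_p \le q^{-1/2}$.  Thus $Q$ is nonconstant and has a root $\xi$ with
  $|x-\xi|_p \le q^{-1/(3k)}$.  For every $y$, the element $l_y(\xi)$ of
  $\Q(\xi)$ has height $O(\log p)$ and lies within $q^{-1/(4k)}$ of $y$.  Now
  apply Lemma \ref{dependent}b.
\end{proof}

Let $\mc{G} \le \Q^{\times}$ be the group generated by the $\frac12$-close
rational numbers of height at most $10R$.  It has rank less than $200$ by
Lemma \ref{dependent}a.  We may therefore fix a set $P$ of fewer than $200$
primes, each at most $M^{10}$ and different from $p$, such that
\begin{equation} \label{detect}
  r \in \mc{G} \text{ and } \ord_{\ell} r = 0 \text{ for all } \ell \in P
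  \quad \Longrightarrow \quad r = \pm 1.
\end{equation}

\begin{lemma} \label{blocks}
  There is a set $H^* \subset H$ with $|H^*| \gg p/\log p$, partitioned into
  blocks, with the following properties.
  \begin{enumerate}
    \item[a.] No ratio of distinct elements of $H^*$ is small.
    \item[b.] Two elements of $H^*$ whose ratio has size at most $M^{10}$ lie
    in the same block.
    \item[c.] For each block, there is an $\eta_0 \in H$ such that every $\eta$
    in the block satisfies $|\eta/\eta_0-r_{\eta}|_p \le q^{-1/2}$ for some
    $r_{\eta} \in \mc{G}$ of height $O(R\log p)$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We use the ball-growing argument of \cite{awerbuch}.  Join two elements of $H$
  if their ratio has size at most $M^{10}$.  Choose a vertex $\eta_0$, and let
  $B_j$ be the ball of radius $j$ about it.  For some $j \le \log_2 p$, we have
  $|B_{j+1}| \le 2|B_j|$.  Make $B_j$ a block, delete $B_{j+1}$ from the graph,
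  and repeat.  The resulting blocks cover at least half of $H$ and satisfy b
  and c.  As there are $O(\log p)$ small elements, we can arrange a by choosing
  a subset of their union greedily.
\end{proof}

\section{The upper bound} \label{upper}

We begin with a sieve estimate, which we prove by the method of Erd\H{o}s
\cite{erdos}.  Set $g(0) = 0$ and $g(-m) = g(m)$.

\begin{lemma} \label{sieve}
  Let $q^{1/3} \le Y \le q^2$.  For $i = 1,2$, let $l_i(k) = u_ik+v_i$ have
  integer coefficients bounded by $q^3$, and set $e_i = \gcd(u_i,v_i)$.  If
  $D = u_1u_2(u_1v_2-u_2v_1)$ is nonzero, then
  $$
    \sum_{1 \le k \le Y} g(l_1(k))g(l_2(k)) \ll \tau(e_1)\tau(e_2)\,YL^{-3/10}.
  $$
\end{lemma}

\begin{proof}
  We have $\sum_{\ell \mid D} 1/\ell \ll \log\log L$.  Replacing $g$ by the
  multiplicative function that agrees with $\tau$ on powers of primes dividing
  $D$ and with $g$ on other prime powers, we may remove the factors $e_i$ and
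  assume that $e_1 = e_2 = 1$.  We omit those $k$ with $l_1(k)l_2(k) = 0$.

  Let $t = \log L/\sqrt{\log\log L}$ and $z = q^{1/t}$.  Let $d_i$ be the
  largest divisor of $l_i(k)$ with no prime factor above $z$.  As
  $|l_i(k)| \le q^6$, we have
  $g(l_i(k)) \le 2^{6t}g(d_i) = L^{o(1)}g(d_i)$.

  Suppose first that $d_1,d_2 \le q^{1/20}$.  Given these divisors, $k$ lies in
  one class modulo their least common multiple $[d_1,d_2]$, and it avoids two
  classes modulo each $\ell \le z$ not dividing $Dd_1d_2$.  By the upper bound
  sieve \cite[Chapter 6]{ik}, there are at most $YL^{-2+o(1)}/[d_1,d_2]$ such
  $k$.  Since $\gcd(d_1,d_2)$ divides $D$, we obtain from \eqref{satotate} that
  $$
    \sum_{d_1,d_2} \frac{g(d_1)g(d_2)}{[d_1,d_2]} \le
    L^{o(1)} \exp\Bigl(\sum_{\ell \le z} \frac{2g(\ell)}{\ell}\Bigr)
    \le L^{16/(3\pi)+o(1)}.
  $$
  This suffices, as $2-16/(3\pi) > 3/10$.

  For the remaining $k$, one of the $l_i(k)$ has a divisor $d$ in
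  $(q^{1/20},q^{1/10}]$ with no prime factor above $z$.  Set
  $s = \log t/\log z$, so that $\ell^s \le 1+t\log\ell/\log z$ for
  $\ell \le z$.  The number of these $k$ is
  $$
    \ll Y\sum_d \frac{1}{d} \le Yq^{-s/20}\prod_{\ell \le z}(1-\ell^{s-1})^{-1}
    \ll YL\,t^{-t/20}e^{O(t)},
  $$
  which is $O(YL^{-A})$ for every fixed $A$.  The inequality
  $\tau(m)^4 \ll \sum_{d \mid m,\, d \le m^{1/20}} \tau(d)^{O(1)}$ of van der
  Corput (see \cite{landreau}) gives $\sum_k \tau(|l_i(k)|)^4 \ll YL^{O(1)}$.
  These $k$ are therefore negligible by H\"older's inequality.
\end{proof}

Here and in the next section, we use the following familiar fact.  If a
rectangle centered at the origin contains two independent vectors of a plane
lattice, then the number of lattice points in it is at most a constant times
its area divided by the covolume.

\begin{proposition} \label{meansquare}
  We have $\|\Theta\|_2 \ll p^{8/9+\ep}$.
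\end{proposition}

\begin{proof}
  Let $c$ divide $q$, and set $y = 1/(c\sqrt{N})$.  For any set $\mc{S}$ of
  positive integers, orthogonality and the Cauchy--Schwarz inequality yield
  \begin{equation} \label{parseval}
    \frac{1}{c}\sum_{a \bmod c}\,
    \Bigl|\sum_{m \in \mc{S}} b_m e^{-2\pi my}e(ma/c)\Bigr|^2
    \ll \sum_{m \in \mc{S}} |b_m|^2e^{-2\pi my}.
  \end{equation}
  The right-hand side is $O(L)$, and it is $O(L/p)$ if $\mc{S}$ consists of
  multiples of $p$.  Applying Lemma \ref{functional} for each $c < q$, we see
  that the nonunits $a$ contribute $O(pL)$ to $\|\Theta\|_2^2$.

  Now take $c = q$.  The map $a \mapsto a^*$ permutes the cosets of $H$ in
  $(\Z/q\Z)^{\times}$.  By Lemma \ref{functional}, it is then enough to bound
  the mean square of $\sum_{\eta} F(\eta a/q+iy)$, as the same argument applies
  to $\bar{f}$.  The terms with $p \mid m$ have mean square $O(pL)$ by
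  \eqref{parseval}.  The mean square of the other terms is
  $(p-1)\sum_{\eta} C(\eta)$, where
  $$
    C(\eta) = \sum_{\substack{(m,m') \in \Lambda_{\eta} \\ m,m' \ge 1,\ p \nmid mm'}}
    b_m\bar{b}_{m'}e^{-2\pi(m+m')y}
  $$
  and $\Lambda_{\eta}$ is the lattice defined by $\eta m \equiv m' \bmod q$.  We
  have $C(\eta) \ll L$ by \eqref{parseval}.  We claim that
  $C(\eta) \ll L^{-2/7}$ if $\eta$ is not small.  This will give
  $$
    \|\Theta\|_2^2 \ll pL\log p + p^2L^{-2/7} \ll p^{16/9}\log p.
  $$

  We take absolute values and divide the sum into dyadic boxes $U \le m < 2U$,
  $V \le m' < 2V$.  Only the $O(L^2)$ boxes with $U,V \le qL^2$ matter.  Consider
  first the terms of a box lying on one line through the origin.  They are
  multiples of a primitive $(u,v) \in \Z^2$ by integers prime to $p$.  Hence
  $(u,v) \in \Lambda_{\eta}$, and so $uv > p^{200}$.  Their contribution is at
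  most
  \begin{equation} \label{ray}
    \frac{\tau(u)\tau(v)}{\sqrt{uv}} \sum_{k \le q^2} \frac{\tau(k)^2}{k}
    \ll p^{-60}L^4,
  \end{equation}
  which is negligible.  A box whose terms are not on one such line has
  $O(UV/q)$ terms, so it contributes $O(q^{-1+\ep}\sqrt{UV})$.  This is
  negligible unless $U,V \ge q^{9/10}$, as we now assume.

  Let $(u,v)$ be a shortest nonzero vector of $\Lambda_{\eta}$ in the maximum
  norm.  Then $|u|,|v| \le \sqrt{q}$, we have $uv \neq 0$, and $\gcd(u,v)$ is a
  power of $p$.  The terms of the box lie on the lines $um'-vm = jq$ with
  $|j| \le J = 2(|u|V+|v|U)/q$.  The line $j = 0$ is covered by \eqref{ray}.  On
  any other, the terms are contained in a progression with difference $(u,v)$
  and length at most $Y+1$, where $Y = \min(U/|u|,V/|v|) \ge q^{2/5}$.  If the
  line contains a term $(m,m')$, then $e_1 = \gcd(u,m)$ and $e_2 = \gcd(v,m')$
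  are prime to $p$ and to each other, and both divide $j$.  Thus
  $e_1e_2$ divides $\gcd(j,uv)$.  Note that
  $$
    \sum_{1 \le |j| \le J} \tau(\gcd(j,uv)) \le 2J\sum_{d \mid uv}\frac{1}{d}
    \ll J\log L
  $$
  and $JY \le 4UV/q$.  By Lemma \ref{sieve}, these lines contribute
  $$
    \ll \frac{\sqrt{UV}}{q}\,e^{-2\pi(U+V)y}\,L^{-3/10}\log L.
  $$
  Summing over dyadic $U$ and $V$ proves the claim.
\end{proof}

\section{The lower bound} \label{lower}

Let $\beta_m = b_me^{-m/\sqrt{M}}$ if $1 \le m \le M$ and $m$ has no prime
factor in $P$, and let $\beta_m = 0$ otherwise.  We define functions on
$\Z/q\Z$ by
$$
  B_{\eta}(a) = \sum_m \beta_m e(m\eta a/q) \qquad \text{and} \qquad
  T = \sum_{\eta \in H^*} B_{\eta}.
$$
As $2M < q$, the norm $\|B_{\eta}\|_4$ is that of $\sum \beta_m e(mx)$ on the
circle.  There, removing the multiples of a prime at most doubles an
$L^4$-norm, and truncating at $M$ changes our series by $O(1)$.  Lemma
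\ref{bloch} therefore gives
\begin{equation} \label{single}
  \|B_{\eta}\|_4 \ll R^{1/2}.
\end{equation}

We require a case of the superorthogonality inequality of Gressman, Pierce,
Roos, and Yung \cite{gpry}, with an error term.

\begin{lemma} \label{super}
  Let $\phi = \sum \phi_j$ be a finite sum of functions on $\Z/q\Z$.  Set
  $s^2 = \sum \|\phi_j\|_4^2$, and let $\mc{D}$ be the sum of
  $\langle \phi_{j_1}\phi_{j_2},\phi_{j_3}\phi_{j_4} \rangle$ over quadruples of
  distinct indices.  Then
  $$
    \|\phi\|_4^4 \ll |\mc{D}|+s^4 \qquad \text{and} \qquad
    |\mc{D}| \ll \|\phi\|_4^4+s^4.
  $$
\end{lemma}

\begin{proof}
  Let $Q = \sum |\phi_j|^2$, so $\|Q\|_2 \le s^2$.  By inclusion and exclusion
  over the coincidences among four indices, $|\phi|^4$ differs pointwise from
  the sum over distinct indices by $O(|\phi|^2Q+|\phi|Q^{3/2}+Q^2)$.  Hence
  $\|\phi\|_4^4-\mc{D} = O(\|\phi\|_4^2s^2+s^4)$, from which both bounds follow.
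\end{proof}

For $\boldsymbol{\eta} = (\eta_1,\ldots,\eta_4) \in H^4$, we set
$I(\boldsymbol{\eta}) = \langle B_{\eta_1}B_{\eta_2},B_{\eta_3}B_{\eta_4}\rangle$.
This is the sum of $\beta_{m_1}\beta_{m_2}\bar{\beta}_{m_3}\bar{\beta}_{m_4}$
over the solutions in $[1,M]^4$ of
\begin{equation} \label{relation}
  m_1\eta_1+m_2\eta_2-m_3\eta_3-m_4\eta_4 \equiv 0 \bmod q.
\end{equation}

\begin{lemma} \label{oneblock}
  For each block $\mc{B}$ of $H^*$, we have
  $\|\sum_{\eta \in \mc{B}} B_{\eta}\|_4^2 \ll |\mc{B}|R$.
\end{lemma}

\begin{proof}
  Suppose that $\boldsymbol{\eta} \in \mc{B}^4$ and that the four integers
  $\ord_{\ell} r_{\eta_i}$ are distinct for some $\ell \in P$.  Given a solution
  of \eqref{relation}, the rational number
  $m_1r_{\eta_1}+m_2r_{\eta_2}-m_3r_{\eta_3}-m_4r_{\eta_4}$ has height $o(L)$
  and $p$-adic absolute value at most $q^{-1/2}$, so it is zero.  This forces
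  $\ell$ to divide some $m_i$.  Thus $I(\boldsymbol{\eta}) = 0$.

  Consequently, if we group the terms of any subsum of
  $\sum_{\eta \in \mc{B}} B_{\eta}$ according to $\ord_{\ell} r_{\eta}$, then
  Lemma \ref{super} applies with $\mc{D} = 0$.  We do this for each
  $\ell \in P$ in turn.  By \eqref{detect} and Lemma \ref{blocks}a, the final
  groups have one term each.  Since $|P| < 200$, the result follows from
  \eqref{single}.
\end{proof}

\begin{lemma} \label{manyblocks}
  The sum of $|I(\boldsymbol{\eta})|$ over the quadruples of distinct elements
  of $H^*$ that do not lie in a single block is $O(p^{2+\ep}R^2)$.
\end{lemma}

\begin{proof}
  Let $W \subseteq \Q^4$ be the span of the solutions of \eqref{relation} in
  $[1,M]^4$.  If there were three independent solutions, then Cramer's rule
  would show that each $\eta_i/\eta_j$ has size at most $6M^3$, contrary to
  Lemma \ref{blocks}b.  We may thus assume that $W$ has dimension $1$ or $2$.
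  The solutions generate a subgroup of index at most $M^2$ in
  $\Lambda = W \cap \Z^4$, so
  \begin{equation} \label{approx}
    |v_1\eta_1+v_2\eta_2-v_3\eta_3-v_4\eta_4|_p \le q^{-2/3}
    \qquad \text{for all } v \in \Lambda.
  \end{equation}

  When $\dim W = 2$, let $\Delta_{ij}$ be the $2 \times 2$ minors of a basis of
  $\Lambda$.  They are at most $M^2$ in absolute value.  For each $k$, the
  vector $v^{(k)} = (\Delta_{ik})_i$ lies in $\Lambda$, and it is nonzero since
  no coordinate vanishes on $W$.  Call $\boldsymbol{\eta}$ {\em special} if
  $\dim W = 2$ and $0 < |\Delta_{ij}| \le p^{200}$ for all $i \neq j$.  We apply
  \eqref{approx} to $v^{(4)}$ and $v^{(3)}$ and use Lemma \ref{linear} with
  $x = \eta_2/\eta_1$.  This shows that each pair $(\eta_1,\eta_2)$ extends to
  $O(p^{\ep})$ special quadruples.  By \eqref{single} and H\"older's inequality,
  they contribute $O(p^{2+\ep}R^2)$ in all.

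  Suppose that $\dim W = 2$ and $\boldsymbol{\eta}$ is not special.  We claim
  that
  \begin{equation} \label{minors}
    |\Delta_{ij}| > p^{200} \quad \text{and} \quad \Delta_{kl} \neq 0
  \end{equation}
  for some ordering $i,j,k,l$ of the four indices.  This is clear if no minor
  vanishes.  If, say, $\Delta_{34} = 0$, then $v^{(3)}$ and $v^{(4)}$ are
  supported on the first two coordinates.  By \eqref{approx}, both have two
  nonzero entries.  As $\eta_1/\eta_2$ is not small, one of the entries of
  $v^{(3)}$ exceeds $p^{200}$ in absolute value, and the claim follows.

  Divide $[1,M]^4$ into $O(L^4)$ dyadic boxes $M_i \le m_i < 2M_i$, and set
  $\Pi = M_1M_2M_3M_4$.  Consider a box containing two independent vectors of
  $\Lambda$.  The projections of $\Lambda$ to the $(i,j)$-plane and the
  $(k,l)$-plane are injective, with covolumes $|\Delta_{ij}|$ and
  $|\Delta_{kl}|$.  Taking the geometric mean of the two resulting bounds, we
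  find that the box has $O(p^{-100}\Pi^{1/2})$ points of $\Lambda$.  The same
  projections and the Cauchy--Schwarz inequality show that the sum of
  $\prod_i \tau(m_i)^2$ over these points is at most
  $$
    \prod_{i=1}^4 \Bigl(\sum_{m < 2M_i} \tau(m)^4\Bigr)^{1/2} \ll \Pi^{1/2}L^{30}.
  $$
  By another application of that inequality, the box contributes
  $O(p^{-50}L^{15})$ to $|I(\boldsymbol{\eta})|$.

  In any other box, and in every box if $\dim W = 1$, the solutions are
  multiples of one primitive vector $v \in \Lambda$ with positive entries.  All
  multiples of $v$ together contribute $O((v_1v_2v_3v_4)^{-1/2+\ep})$.  This is
  $O(p^{-20})$ unless every $v_i$ is at most $p^{60}$, and by \eqref{minors},
  there is at most one $v$ of the latter kind.  For nonspecial
  $\boldsymbol{\eta}$, we conclude that
  $$
    |I(\boldsymbol{\eta})| \ll (v_1v_2v_3v_4)^{-1/2+\ep} + p^{-4},
  $$
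  the first term being absent if there is no such $v$.  By \eqref{approx}, a
  given $v$ occurs for at most $p^3$ quadruples.  We use this when
  $v_1v_2v_3v_4 \le p$, and otherwise we use that there are at most $p^4$
  quadruples.  The total is $O(p^{7/2+\ep})$, which is acceptable since
  $R^2 \ge p^{1.53}$.
\end{proof}

\begin{corollary} \label{fourth}
  We have $\|T\|_4 \ll p^{1/2+\ep}R^{1/2}$.
\end{corollary}

\begin{proof}
  By Lemma \ref{oneblock} and the second bound of Lemma \ref{super}, the sum of
  $I(\boldsymbol{\eta})$ over the quadruples of distinct elements of a block
  $\mc{B}$ is $O(|\mc{B}|^2R^2)$.  Now combine Lemma \ref{manyblocks} with the
  first bound of Lemma \ref{super}.
\end{proof}

\begin{proposition} \label{spread}
  Uniformly in $c \in \C$, we have
  $\|\Theta-c\|_{4/3} \gg p^{8/9-1/200-\ep}$.
\end{proposition}

\begin{proof}
  We first remove the Euler factors at $P$.  Define $\kappa_d$ by
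  $$
    \sum_d \kappa_d d^{-s} =
    \prod_{\ell \in P} (1-a_{\ell}\ell^{-1-s}+\psi(\ell)\ell^{-1-2s}),
  $$
  and set $\Theta'(a) = \sum_d \kappa_d(\Theta(da)-c)$.  The integers $d$ that
  occur are prime to $p$ and at most $q^{o(1)}$, and $\sum |\kappa_d| \ll 1$.
  Thus $\|\Theta'\|_{4/3} \ll \|\Theta-c\|_{4/3}$.  Let $b'_m$ be $b_m$ if $m$
  has no prime factor in $P$ and $0$ otherwise, so that
  $b'_m = \sum_{d \mid m} \kappa_d b_{m/d}$.  If $d$ does not divide $\{\xi\}$,
  then $\{\xi/d\} > q/d$.  Hence
  $$
    \sum_d \kappa_d b_{\{\xi/d\}} = b'_{\{\xi\}} + O(q^{-1/5}).
  $$
  As $B_1$ has mean zero, Lemma \ref{fourier} now yields
  $$
    \langle \Theta',B_1 \rangle = \sum_m \bar{\beta}_m \sum_{\eta \in H}
    \bigl(b'_{\{\eta m\}}+O(q^{-1/5})\bigr).
  $$
  The error terms and the terms with $\{\eta m\} > M^{10}$ contribute
  $O(pM(q^{-1/5}+M^{-3}))$, which is $o(1)$.  In any other nonzero term,
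  $\{\eta m\}/m$ is a positive element of $\mc{G}$ and a unit at each prime of
  $P$.  By \eqref{detect}, we then have $\eta = 1$.  Therefore,
  $$
    \langle \Theta',B_1 \rangle = \sum_{m \le M} |b'_m|^2e^{-m/\sqrt{M}} + o(1).
  $$
  Since $\sum_j |b_{\ell^j}|^2 \le 12$ for each $\ell$, this sum is at least
  $e^{-1}12^{-200}\sum_{m \le \sqrt{M}} |b_m|^2$, which is $\gg R$ by
  \eqref{standard}.

  Finally, $\Theta'$ is invariant under $H$, so
  $$
    |H^*|R \ll |\langle \Theta',T \rangle| \le \|\Theta'\|_{4/3}\|T\|_4.
  $$
  Corollary \ref{fourth} gives $\|\Theta'\|_{4/3} \gg p^{1/2-\ep}R^{1/2}$, and
  $R \ge p^{7/9-1/100}$.
\end{proof}

\section{Iwasawa theory} \label{iwasawa}

By the rationality of modular symbols \cite{shimura}, there are a function
$r \mapsto [r]$ from $\Q/\Z$ to $\mc{O}$ and periods
$\Omega_{\sigma} \in \C^{\times}$ such that
$$
  \sigma([r]) = \frac{F_{\sigma}(r)+F_{\sigma}(-r)}{2\Omega_{\sigma}}
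$$
for each embedding $\sigma \colon K \to \C$.  Here, the subscript $\sigma$
indicates that $f$ is replaced by the newform $f^{\sigma}$.  We fix these
independently of $p$.  Another choice multiplies the symbols by an element of
$K^{\times}$, which has no effect at large primes.  As $-1 \in H$, the sums in
\eqref{theta} satisfy
\begin{equation} \label{compare}
  \sigma(\theta_n(a)) = \Theta_{\sigma}(a)/\Omega_{\sigma}
  \qquad \text{for all } a \in \Z/q\Z.
\end{equation}

\begin{theorem} \label{ideal}
  For all sufficiently large $p$ and all $n$ with
  $p^{7/9} \le n\log p \le 2p^{7/9}$, the ideal $\mf{c}_n$ is nonzero and has
  norm at most $p^{9[K:\Q]/10}$.
\end{theorem}

\begin{proof}
  For $x \in K$, let $\nu(x) = \max_{\sigma}|\sigma(x)|$.  Choose a unit $a_0$ of
  $\Z/q\Z$ that minimizes $\nu(\theta_n(a_0))$, and set
  $u(a) = \nu(\theta_n(a)-\theta_n(a_0))$.  We apply Proposition
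  \ref{meansquare} to each $f^{\sigma}$ and Proposition \ref{spread} to $f$.  By
  \eqref{compare}, we obtain
  $$
    \|u\|_2 \ll p^{8/9+\ep} \qquad \text{and} \qquad
    \|u\|_{4/3} \gg p^{8/9-1/200-\ep}.
  $$
  The restriction of $u$ to the nonunits has $L^{4/3}$-norm at most
  $p^{-1/4}\|u\|_2$.  Its restriction $u_0$ to the units therefore satisfies the
  same two bounds.  In particular, $\mf{c}_n \neq 0$.

  Let $\rho^{[K:\Q]}$ be the norm of $\mf{c}_n$, with $\rho > 0$.  Any nonzero
  $x \in \mf{c}_n$ has $\nu(x) \ge \rho$, so
  $u_0^{4/3} \le \rho^{-2/3}u_0^2$.  It follows that
  $$
    \rho \le \|u_0\|_2^3\,\|u_0\|_{4/3}^{-2} \ll p^{8/9+1/100+5\ep}.
  $$
  As $8/9+1/100 < 9/10$, we are done.
\end{proof}

\begin{corollary} \label{inert}
  For $p$ and $n$ as in Theorem \ref{ideal}, the ideal $\mf{c}_n$ is prime to
  $p$ if $p$ is inert in $K^+$.
\end{corollary}

\begin{proof}
  The field $K$ is totally real or CM.  By \eqref{compare} and the last
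  statement of Lemma \ref{functional}, we have
  $\theta_n(a) = \kappa\psi(q)\overline{\theta_n(a^*)}$ for all units $a$, with
  $\kappa \in \C^{\times}$ independent of $p$ and $n$.  Since $\theta_n$ is not
  identically zero on units, $\kappa$ lies in $K$.  Thus
  $\mf{c}_n = \kappa\bar{\mf{c}}_n$, and we may assume that $p$ is unramified in
  $K$ and prime to $\kappa$.  If a prime above $p$ divided $\mf{c}_n$, then so
  would its complex conjugate, and hence so would $p$.  The norm of $\mf{c}_n$
  is too small for this.
\end{proof}

Let $\mf{p}$ be an ordinary prime above $p$, and let
$\alpha \in \mc{O}_{\mf{p}}^{\times}$ be the unit root of $X^2-a_pX+\psi(p)p$.
The $p$-adic $L$-function of $f$ over the cyclotomic $\zp$-extension
\cite{mtt} is the $\mc{O}_{\mf{p}}$-valued measure on $\zp^{\times}/H$ that
assigns to the image of $a+p^j\zp$ the value
\begin{equation} \label{measure}
  \alpha^{-j}\bigl(\theta_j(a)-\psi(p)\alpha^{-1}\theta_{j-1}(a)\bigr)
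\end{equation}
for each $j \ge 1$.  The invariant $\mu_{\mf{p}}(f)$ is the least
$\mf{p}$-adic order of these values.

\begin{proof}[Proof of Theorem A]
  The function $\theta_0$ is constant.  By \eqref{measure} and induction on $j$,
  every $\theta_j$ is constant on units modulo $\mf{p}^{\mu_{\mf{p}}(f)}$.  Thus
  $\prod_{\mf{p}} \mf{p}^{\mu_{\mf{p}}(f)}$ divides $\mf{c}_n$.  For large $p$,
  there exists $n$ as in Theorem \ref{ideal}, and $\mf{p}$ has norm
  $p^{[K_{\mf{p}}:\Q_p]}$.  Part a now follows from that theorem and part b from
  Corollary \ref{inert}.
\end{proof}

\begin{remark}
  Theorem \ref{ideal} and Corollary \ref{inert} do not assume that $f$ is
  ordinary.  For $j \ge 0$, the sum of $\theta_{j+2}$ over the lifts of
  $a \in (\Z/p^{j+1}\Z)^{\times}$ is $a_p\theta_{j+1}(a)-\psi(p)\theta_j(a)$.
  Suppose that $\mf{p}$ divides $a_p$ and that $p$ is large and inert in $K^+$.
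  Corollary \ref{inert} applies to integers $n$ of both parities, so $\theta_j$
  is nonzero modulo $\mf{p}$ on units for all large $j$.  That is, the two
  invariants $\mu^{\pm}$ attached to the Mazur--Tate elements in \cite{pw}
  vanish.
\end{remark}

We turn to Selmer groups.  For an elliptic curve $E$ over $\Q$ and a number
field $k$, let $X(E/k_{\infty})$ denote the Pontryagin dual of the $p$-primary
Selmer group of $E$ over the cyclotomic $\zp$-extension of $k$.

\begin{corollary} \label{selmer}
  Let $E$ be an elliptic curve over $\Q$ without complex multiplication, and
  let $k$ be an abelian number field with Galois group of exponent $m$.  For
  all sufficiently large primes $p$ of good ordinary reduction, the
  $\mu$-invariant of $X(E/k_{\infty})$ is at most $\frac{9}{10}[k:\Q]$.  If,
  moreover, $p$ and $-1$ generate $(\Z/m\Z)^{\times}$, then $X(E/k_{\infty})$ is
  finitely generated over $\zp$.
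\end{corollary}

\begin{proof}
  We may assume that $p$ is unramified in $k$ and prime to $[k:\Q]$.  After an
  unramified extension of scalars, $X(E/k_{\infty})$ is then the direct sum of
  the dual Selmer groups over $\Q_{\infty}$ of the newforms $f_{\chi}$ attached
  to the twists of $E$ by the characters $\chi$ of $\Gal(k/\Q)$.

  Kato \cite[Theorem 17.4]{kato} proved that the dual Selmer group of a newform
  at a good ordinary prime above an odd $p$ is torsion.  He also proved that its
  characteristic ideal contains the $p$-adic $L$-function, formed with integrally
  normalized periods, if the image of the absolute Galois group of
  $\Q(\mu_{p^{\infty}})$ on the chosen lattice contains $SL_2(\zp)$.  This
  hypothesis holds for each $f_{\chi}$ and all large $p$ by Serre's open image
  theorem for $E$ over $k$ \cite{serre}.  For large $p$, those periods differ
  from our fixed ones by units.  The $\mu$-invariant of each summand is thus
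  bounded by the analytic one.

  As $E$ has no complex multiplication, the coefficient field of $f_{\chi}$ is
  $\Q(\chi)$.  Summing Theorem A.a over the Galois orbits of characters gives the
  first statement.  If $p$ and $-1$ generate $(\Z/m\Z)^{\times}$, then $p$ is
  inert in each $\Q(\chi)^+$, and Theorem A.b gives the second.
\end{proof}

\section{Examples} \label{examples}

The condition on $p$ in Corollary \ref{selmer} holds for all $p > 3$ when $m$
divides $4$ or $6$.  For instance, if $k$ is a cyclic cubic field, then
$X(E/k_{\infty})$ is finitely generated over $\zp$ for almost all ordinary $p$,
whatever the rank of $E(k)$.  If $k$ is cyclic of degree $5$, then the same is
true for almost all ordinary $p \equiv \pm 2 \bmod 5$.

If $[K^+:\Q]$ is prime, then a positive proportion of primes are inert in $K^+$
by the Chebotarev density theorem.  Suppose, for example, that $K$ is real
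quadratic.  Theorem A then gives $\mu_{\mf{p}}(f) = 0$ at almost all inert
ordinary primes.  At almost all split primes $p = \mf{p}\mf{p}'$ with both
factors ordinary, it gives $\mu_{\mf{p}}(f)+\mu_{\mf{p}'}(f) \le 1$.

We do not know how to exclude the value $1$ here.  The ideal $\mf{p}$ is a
lattice with spacing about $p^{1/2}$, whereas Proposition \ref{spread} shows
that the sums $\theta_n$ are spread over a much wider range.  A better upper
bound in Proposition \ref{meansquare} would therefore not be enough to treat
this case.

\begin{thebibliography}{99}

\bibitem{awerbuch} B. Awerbuch, Complexity of network synchronization,
{\em J. ACM} {\bf 32} (1985), 804--823.

\bibitem{blght} T. Barnet-Lamb, D. Geraghty, M. Harris, and R. Taylor, A family
of Calabi--Yau varieties and potential automorphy II, {\em Publ. Res. Inst.
Math. Sci.} {\bf 47} (2011), 29--98.

\bibitem{bm} V. Blomer and Ph. Michel, The unipotent mixing conjecture,
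{\em J. Anal. Math.} {\bf 151} (2023), 25--57.

\bibitem{bgks} J. Bourgain, M. Garaev, S. Konyagin, and I. Shparlinski, On the
hidden shifted power problem, {\em SIAM J. Comput.} {\bf 41} (2012),
1524--1557.

\bibitem{chak} A. Chakravarthy, The Iwasawa $\mu$-invariants of elliptic curves
over $\Q$, preprint, 2024.

\bibitem{chinta} G. Chinta, Analytic ranks of elliptic curves over cyclotomic
fields, {\em J. Reine Angew. Math.} {\bf 544} (2002), 13--24.

\bibitem{epw} M. Emerton, R. Pollack, and T. Weston, Variation of Iwasawa
invariants in Hida families, {\em Invent. Math.} {\bf 163} (2006), 523--580.

\bibitem{erdos} P. Erd\H{o}s, On the sum $\sum_{k=1}^x d(f(k))$, {\em J. London
Math. Soc.} {\bf 27} (1952), 7--15.

\bibitem{fw} B. Ferrero and L. Washington, The Iwasawa invariant $\mu_p$
vanishes for abelian number fields, {\em Ann. of Math.} {\bf 109} (1979),
377--395.

\bibitem{greenberg} R. Greenberg, Iwasawa theory for elliptic curves, in
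{\em Arithmetic Theory of Elliptic Curves}, Lecture Notes in Math. {\bf 1716},
Springer, 1999, 51--144.

\bibitem{gv} R. Greenberg and V. Vatsal, On the Iwasawa invariants of elliptic
curves, {\em Invent. Math.} {\bf 142} (2000), 17--63.

\bibitem{gpry} P. Gressman, L. Pierce, J. Roos, and P.-L. Yung, A new type of
superorthogonality, {\em Proc. Amer. Math. Soc.} {\bf 152} (2024), 665--675.

\bibitem{holowinsky} R. Holowinsky, Sieving for mass equidistribution,
{\em Ann. of Math.} {\bf 172} (2010), 1499--1516.

\bibitem{ik} H. Iwaniec and E. Kowalski, {\em Analytic Number Theory}, Amer.
Math. Soc. Colloq. Publ. {\bf 53}, 2004.

\bibitem{kato} K. Kato, $p$-adic Hodge theory and values of zeta functions of
modular forms, {\em Ast\'erisque} {\bf 295} (2004), 117--290.

\bibitem{landreau} B. Landreau, A new proof of a theorem of van der Corput,
{\em Bull. London Math. Soc.} {\bf 21} (1989), 366--368.

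\bibitem{makarov} N. Makarov, On the distortion of boundary sets under conformal
mappings, {\em Proc. London Math. Soc.} {\bf 51} (1985), 369--384.

\bibitem{mtt} B. Mazur, J. Tate, and J. Teitelbaum, On $p$-adic analogues of the
conjectures of Birch and Swinnerton-Dyer, {\em Invent. Math.} {\bf 84} (1986),
1--48.

\bibitem{pw} R. Pollack and T. Weston, Mazur--Tate elements of nonordinary
modular forms, {\em Duke Math. J.} {\bf 156} (2011), 349--385.

\bibitem{rohrlich} D. Rohrlich, On $L$-functions of elliptic curves and
cyclotomic towers, {\em Invent. Math.} {\bf 75} (1984), 409--423.

\bibitem{serre} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini
des courbes elliptiques, {\em Invent. Math.} {\bf 15} (1972), 259--331.

\bibitem{shimura} G. Shimura, On the periods of modular forms, {\em Math. Ann.}
{\bf 229} (1977), 211--221.

\end{thebibliography}
\end{document}
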